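\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{mtheorem}{Theorem}
\newtheorem{mcorollary}[mtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\eqdef}{\stackrel{\scriptscriptstyle\rm def}{=}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\vol}{vol}
\def\cC{\mathcal C}
\def\cO{\mathcal O}
\def\cP{\mathcal P}
\def\cQ{\mathcal Q}
\def\cR{\mathcal R}
\def\cU{\mathcal U}
\def\cV{\mathcal V}
\def\fX{\mathfrak X}
\def\conorm{\mathbf m}

\begin{document}

\title[Generic conservative diffeomorphisms]{Generic conservative diffeomorphisms:\\ The Bernoulli property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
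We prove that a $C^1$-generic volume-preserving diffeomorphism of a closed connected manifold either has all its Lyapunov exponents equal to zero almost everywhere or is isomorphic to a Bernoulli shift. This answers a question of Avila, Crovisier, and Wilkinson, who pointed out that generic mixing was unknown even for Anosov diffeomorphisms.

We isolate three axioms which hold for the smooth approximations of a generic map of positive entropy. Under these axioms, most orbits of every $C^1$-close volume-preserving map are essentially concatenations of pieces from one finite skeleton. The pieces follow each other almost independently. This gives an approximation in distribution and in entropy, and hence in Ornstein's metric.

The axioms allow zero exponents. They also yield a stability theorem for Bernoulli diffeomorphisms under $C^1$ perturbations.
\end{abstract}

\maketitle
\tableofcontents

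\section{Introduction}

This paper determines the $C^1$-generic volume-preserving diffeomorphisms of positive entropy up to measure-theoretic isomorphism: they are Bernoulli shifts, see Theorem~\ref{t:main}. The result is a $C^1$-generic counterpart of Pesin's theorem~\cite{Pes} and answers a question of Avila, Crovisier, and Wilkinson~\cite{ACW}.\footnote{Question 3 in the arXiv version of~\cite{ACW} asks whether generic nonuniformly Anosov diffeomorphisms are Bernoulli. It is followed by the comment that genericity of mixing is open even among $C^1$ Anosov diffeomorphisms.}

For $C^2$ maps, the way from hyperbolicity to the Bernoulli property goes through bounded distortion and absolute continuity of the invariant foliations. Both fail in the $C^1$ category~\cite{RY}, and a $C^1$ expanding map preserving Lebesgue measure need not even be ergodic~\cite{Qua}. Ergodicity and weak mixing can nevertheless be passed from a dense set of smooth maps to a residual set of $C^1$ maps, because they are $G_\delta$ conditions. This is not available for mixing, which among all measure-preserving transformations is dense but meager.

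To state what is known, let $M$ be a closed connected manifold of dimension at least two with a smooth probability volume $m$. Let $\Diff^1_m(M)$ be the space of $C^1$ diffeomorphisms preserving $m$. A map in this space is \emph{nonuniformly Anosov} if it has a dominated splitting $TM=E^+\oplus E^-$ such that, almost everywhere, the Lyapunov exponents along $E^+$ are positive and those along $E^-$ are negative. After work by Ma\~n\'e, Bochi~\cite{Boc}, and Avila and Bochi~\cite{AB}, among others, it was proved in~\cite{ACW} that there is a residual set $\cR_0\subset\Diff^1_m(M)$ in which every map satisfies one of the following:
\begin{itemize}
\item all its Lyapunov exponents vanish almost everywhere, or
\item it is nonuniformly Anosov and weakly mixing.
\end{itemize}
The entropy is zero in the first case, by Ruelle's inequality, and positive in the second, by~\cite{ST}. Here is our main result.

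\begin{mtheorem}\label{t:main}
There is a residual set $\cR\subset\Diff^1_m(M)$ such that for every $f\in\cR$ either all Lyapunov exponents vanish almost everywhere or $(f,m)$ is isomorphic to a Bernoulli shift.
\end{mtheorem}

Together with Ornstein's isomorphism theorem, this gives the following.

\begin{mcorollary}
Every $f\in\cR$ with positive metric entropy is a $K$-automorphism and is mixing of all orders. Two such maps are isomorphic if and only if they have the same entropy. In particular, $C^1$-generic volume-preserving Anosov diffeomorphisms are mixing.
\end{mcorollary}

Behind Theorem~\ref{t:main} is a statement about \emph{all} small $C^1$ perturbations of a given map. Its simplest form, which allows zero exponents, is as follows.

\begin{mtheorem}\label{t:stable}
Let $f\in\Diff^1_m(M)$ be Bernoulli. Assume that $f$ has a dominated splitting $E^+\oplus E^-$ whose exponents are positive along $E^+$ and nonpositive along $E^-$.

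Then for every $\varepsilon>0$ and every $g\in\Diff^1_m(M)$ sufficiently $C^1$-close to $f$ there is an $(f\times g)$-invariant probability $\lambda$ on $M\times M$, with both marginals equal to $m$, such that
\[
\lambda\{(x,y)\colon d(x,y)>\varepsilon\}<\varepsilon.
\]
\end{mtheorem}

The abstract part of the argument also applies to dissipative systems.

\begin{mtheorem}\label{t:attr}
Let $\Gamma$ be a topologically mixing hyperbolic attractor of a $C^1$ diffeomorphism $f_0$. For $C^1$-generic $f$ near $f_0$, the potential $-\log\Jac(Df|_{E^u})$ has a unique equilibrium state on the continuation of $\Gamma$, and this measure is Bernoulli.
\end{mtheorem}

Uniqueness in Theorem~\ref{t:attr}, and the fact that this measure is physical, are due to Qiu~\cite{Qiu}. What we add is the Bernoulli property.

Our notion of skeleton comes from the work of D\'iaz, Gelfert, and Rams~\cite{DGR} on nonhyperbolic skew-products. They represent an ergodic measure by a \emph{skeleton}, a finite family of orbit pieces which carries its entropy, its exponent, and its Birkhoff averages. They join these pieces by transitions of variable length, each ending in an expanding covering (compare also~\cite{LS}). Only subexponential distortion is needed, so the construction works for $C^1$ maps, and it approximates the measure both in the weak$\ast$ topology and in entropy.

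We use skeletons to analyze a given measure instead of building a new one. The skeleton is taken from a Bernoulli component of a smooth map. We then show that the volume, viewed as an invariant measure of any $C^1$-close map, concatenates the pieces of this skeleton almost independently. By Ornstein's theory, approximation of a Bernoulli process in distribution and in entropy implies approximation in the $\bar d$ metric, and the Bernoulli property passes to $\bar d$ limits.

The main difficulty lies in the order of the quantifiers. A smooth approximation of a generic map is only known to have a Bernoulli component of volume $1-\varepsilon$. The error in entropy that Ornstein's theorem tolerates depends on this component and may be much smaller than $\varepsilon$. So a lower bound for the total entropy of the perturbed map is not enough. We need a bound for the entropy of the skeleton pieces alone, whatever happens between them. This is Proposition~\ref{p:volume}.

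Several ingredients have a history. Ornstein and Weiss~\cite{OW} used finite determination to prove stability results of the type of Theorem~\ref{t:stable} for smooth hyperbolic systems. Category arguments giving the Bernoulli property are known in abstract ergodic theory, see~\cite{GTW}. The comparison of a generic map with the ergodic components of its smooth approximations follows~\cite{AB}. The two lemmas of Section~\ref{ss:dist} are versions of Ma\~n\'e's volume estimate (see~\cite{ST}) and of the hyperbolic times of~\cite{ABV}. We say nothing about generic maps of zero entropy, or about generic symplectic maps with zero central exponents.

The axioms are stated in Section~\ref{s:setting}, and Section~\ref{s:tools} collects the tools on processes and on distortion. Skeletons and the main technical theorem appear in Section~\ref{s:skeleton}. That theorem is proved in Sections~\ref{s:volume} and~\ref{s:process}. Section~\ref{s:proofs} contains the proofs of Theorems~\ref{t:main}, \ref{t:stable}, and~\ref{t:attr}, and Section~\ref{s:examples} gives examples. The Appendix lists the facts (O1)--(O4) that we quote from Ornstein's theory.

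\section{Nonuniformly expanding setting}\label{s:setting}

\subsection{Standing notation}

Fix a Riemannian metric on $M$. For an injective linear map $L$, let $\conorm(L)$ be the minimum of $\lVert Lv\rVert$ over unit vectors $v$. Unless stated otherwise, neighborhoods of diffeomorphisms are taken in $\Diff^1_m(M)$. For a function $\varphi$ and a map $S$ we write
\[
\varphi^S_n\eqdef\sum_{j=0}^{n-1}\varphi\circ S^j.
\]

Let $\cP$ be a finite Borel partition. The \emph{$(S,\cP,n)$-name} of a point $x$ is the sequence of the atoms containing $x,Sx,\ldots,S^{n-1}x$. An $S$-invariant probability $\nu$ defines a shift-invariant probability on $\cP^{\mathbb Z}$, the \emph{process} $[S,\nu,\cP]$.

We call $\cP$ \emph{regular} if its atoms have boundaries of volume zero. There are regular partitions of arbitrarily small diameter. If $\cP$ is regular then, by dominated convergence, the volume of the set of points with a given $(S,\cP,n)$-name depends continuously on $S\in\Diff^1_m(M)$.

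\subsection{Axioms}

Let $T\in\Diff^1_m(M)$ and $\varepsilon\in(0,1)$. In the applications, $T$ is an iterate of the map under study.

\medskip\noindent\textbf{Axiom Dom (Domination).}
There is a nontrivial continuous invariant splitting $E^+\oplus E^-$ of the tangent bundle such that
\[
\lVert DT|_{E^-(x)}\rVert<\tfrac13\,\conorm(DT|_{E^+(x)})\quad\text{for all }x\in M.
\]

This condition is open, and the splitting depends continuously on the map. We put
\[
\varphi(x)\eqdef\log\Jac(DT|_{E^+(x)}).
\]

\medskip\noindent\textbf{Axiom Exp($\varepsilon$) (Robust expansion on a large set).}
There are constants $c,K>0$ and a continuous function $\psi<\log\conorm(DT|_{E^+})$ such that, for every $S$ in a neighborhood of $T$, the set
\begin{equation}\label{e:block}
\Lambda_S\eqdef\Big\{x\colon\sum_{j=1}^n\psi(S^{-j}x)\ge cn-K\ \text{ for all }n\ge1\Big\}
\end{equation}
has volume greater than $1-\varepsilon$.

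\medskip\noindent\textbf{Axiom Ber($\varepsilon$) (Large Bernoulli component).}
There is a $T$-invariant set $B$ with $m(B)>1-\varepsilon$ such that the measure $\mu\eqdef m|_B/m(B)$ is Bernoulli for $T$ and satisfies $h(T,\mu)\le\int\varphi\,d\mu$.

\medskip

By Ruelle's inequality, the last condition holds whenever the exponents of $\mu$ are positive along $E^+$ and nonpositive along $E^-$. The second axiom will be obtained from the next lemma.

\begin{lemma}[Ergodicity gives large sets]\label{l:block}
Let $T\in\Diff^1_m(M)$ be ergodic and let $\psi$ be continuous with $\int\psi\,dm>2c>0$. For every $\varepsilon>0$ there is $K>0$ such that the set~\eqref{e:block} has volume greater than $1-\varepsilon$ for all $S$ near $T$.
\end{lemma}

\begin{proof}
Let $\Psi_S\eqdef\frac1q\sum_{j=1}^q\psi\circ S^{-j}$ and $G_S\eqdef\max\{2c-\Psi_S,0\}$. By the ergodic theorem we can fix $q$ with $\int G_T\,dm<c\varepsilon$. The same inequality holds for $S$ near $T$.

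Apply the maximal ergodic inequality to $S^{-q}$. Outside a set of volume less than $\varepsilon$, all Birkhoff averages of $G_S$ are at most $c$, and hence all those of $\Psi_S$ are at least $c$. This gives the inequality in~\eqref{e:block} with $K=0$ when $q$ divides $n$. It therefore holds for all $n$ with $K=q(\lVert\psi\rVert_\infty+c)$.
\end{proof}

\section{Some general tools}\label{s:tools}

\subsection{Approximation in distribution and in entropy}

We need finite determination for approximating processes which may not be ergodic. The distance $\bar d$ is defined in the Appendix.

\begin{lemma}\label{l:fd}
Let $\beta$ be a Bernoulli process and $\varepsilon>0$. There are $n_0\ge1$ and $\gamma>0$ with the following property. Let $\nu$ be a process on the same alphabet whose distribution of words of length $n_0$ is $\gamma$-close in $\ell^1$ to that of $\beta$, and assume that $h(\nu)\ge h(\beta)-\gamma$. Then $\bar d(\nu,\beta)<\varepsilon$.
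\end{lemma}

\begin{proof}
It suffices to show that $\bar d(\nu_i,\beta)\to0$ whenever $\nu_i\to\beta$ weak$\ast$ and $\liminf h(\nu_i)\ge h(\beta)$. Let $\tau_i$ be the ergodic decomposition of $\nu_i$. Every limit of the $\tau_i$ has barycenter $\beta$, which is an extreme point. Hence $\tau_i$ converges to the Dirac mass at $\beta$.

Entropy is bounded and upper semicontinuous, so the $\tau_i$-integral of the positive part of $h(\cdot)-h(\beta)$ tends to zero. Since $\int h\,d\tau_i=h(\nu_i)$, so does the integral of the negative part. By (O1), $\bar d(\cdot,\beta)$ tends to zero in $\tau_i$-probability. This function is bounded, convex, and lower semicontinuous, so
\[
\bar d(\nu_i,\beta)\le\int\bar d(\cdot,\beta)\,d\tau_i\longrightarrow0.\qedhere
\]
\end{proof}

\subsection{Distortion}\label{ss:dist}

Assume that $T$ satisfies Axioms Dom and Exp($\varepsilon$), and fix $\delta>0$. Let $u=\dim E^+$ and consider the cones
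\[
\cC_a(x)\eqdef\{v^++v^-\colon v^\pm\in E^\pm(x),\ \lVert v^-\rVert\le a\lVert v^+\rVert\}.
\]
We say that two points $y,y'$ near $x$ are \emph{aligned at $x$} if $\exp_x^{-1}y-\exp_x^{-1}y'\in\cC_1(x)$.

We choose a small $a>0$, and then a small $\rho>0$ and a neighborhood $\cV$ of $T$, so that the following holds for all $S\in\cV$ and $x\in M$:
\begin{itemize}
\item[(D1)] $DS(\cC_a(x))\subset\cC_a(Sx)$ and $m(\Lambda_S)>1-\varepsilon$.
\item[(D2)] If $d(x,y)\le\rho$ and $V\subset\cC_a(y)$ is a $u$-dimensional subspace, then
\[
\lvert\log\Jac(DS|_V)-\varphi(x)\rvert\le\delta,\qquad
\lvert\varphi(y)-\varphi(x)\rvert\le\delta,\qquad
\conorm(DS|_V)\ge e^{\psi(x)}.
\]
\item[(D3)] If $y,y'$ are within $\rho$ of $x$ and aligned at $x$, then $Sy,Sy'$ are aligned at $Sx$.
\end{itemize}
The first two conditions follow from the axioms and continuity. For the third, note that in exponential charts $Sy-Sy'$ is the image of $y-y'$ under an average of derivatives of $S$. This average is close to $DT(x)$, which maps $\cC_1$ into $\cC_{1/3}$.

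An \emph{admissible manifold} is a $u$-dimensional embedded $C^1$ submanifold $D$, without boundary, which is tangent to $\cC_a$. By (D1), its images under $S\in\cV$ are admissible. We write $D(z,t)$ for its closed intrinsic balls and $\vol_D$ for its volume. Put
\[
s\eqdef e^{-K}\rho/20,
\]
and call $(D,z)$ a \emph{pointed disk} if $D$ is admissible and $D(z,10s)$ is compact.

Let $(D,z)$ be a pointed disk and $x\in D(z,2s)$. In the chart $\exp_x$, the projection of $D(z,10s)$ to $E^+(x)$ along $E^-(x)$ is locally almost an isometry, provided $a$ and $\rho$ were chosen small. By lifting segments, we see that $D(z,2s)$ lies in a graph of small slope, contained in $D$, over the ball of radius $3s$ around the projection of $z$. Consequently:
\begin{itemize}
\item[(D4)] Any two points of $D(z,2s)$ are aligned at $x$. Moreover, $\vol_D D(z,s/2)\ge v$ for a constant $v>0$ independent of the pointed disk.
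\end{itemize}

\begin{lemma}[Volume of dynamical balls]\label{l:ball}
There is $C_1$ such that for every $S\in\cV$, every pointed disk $(D,z)$, every $x\in D(z,2s)$, and every $N\ge1$, the set
\[
W\eqdef\{y\in D(z,2s)\colon d(S^iy,S^ix)\le\rho\text{ for }0\le i<N\}
\]
satisfies $\vol_D W\le C_1\exp(\delta N-\varphi^S_N(x))$.
\end{lemma}

\begin{proof}
By (D4) and (D3), any two points of $S^{N-1}W$ are aligned at $x'=S^{N-1}x$. Hence, in the chart at $x'$, this set projects injectively into a bounded part of $E^+(x')$. It lies in an admissible manifold, on which the Jacobian of the projection is bounded below. Thus its volume is bounded by a constant.

By (D2), the Jacobian of $S^{N-1}$ along $D$ is at least $\exp(\varphi^S_{N-1}(x)-\delta N)$ on $W$. Since $\varphi$ is bounded, the lemma follows.
\end{proof}

Fix $N_0$ such that $10e^{K-cN_0}\le1$.

\begin{lemma}[Expanding covering]\label{l:cover}
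Let $S\in\cV$, let $(D,z)$ be a pointed disk, and let $x\in D(z,s)$. Assume that $\ell\ge N_0$ and $S^\ell x\in\Lambda_S$, and put $D'=S^\ell D$.

Then $(D',S^\ell x)$ is a pointed disk. Every $y\in S^{-\ell}\big(D'(S^\ell x,10s)\big)$ lies in $D(z,2s)$ and satisfies $d(S^iy,S^ix)\le\rho/2$ for $0\le i\le\ell$.
\end{lemma}

\begin{proof}
Take a curve in $D'$ of length $L\le15s$ starting at $S^\ell x$. As long as its preimages stay within $\rho$ of the corresponding iterates of $x$, condition (D2) and~\eqref{e:block} bound the length of the $j$th preimage by
\[
L\exp\Big(-\sum_{i=1}^j\psi(S^{\ell-i}x)\Big)\le Le^{K-cj}<\rho.
\]
Applying this to initial subcurves shows that no preimage reaches distance $\rho$. So the bound holds for all $j\le\ell$.

It follows that the intrinsic distance between $S^{\ell-j}y$ and $S^{\ell-j}x$ is at most $10se^{K-cj}$. This is at most $\rho/2$ for all $j$, and at most $s$ for $j=\ell$. In particular, $D'(S^\ell x,10s)$ is a closed subset of the compact set $S^\ell(D(z,2s))$.
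\end{proof}

\section{Skeletons}\label{s:skeleton}

In this section $T$ satisfies the three axioms, and $\mu$ is the measure in Axiom Ber($\varepsilon$). Given a regular partition $\cP$, we write
\[
\beta\eqdef[T,\mu,\cP],\qquad h\eqdef h(\beta),\qquad\chi\eqdef\int\varphi\,d\mu.
\]
The following definition is adapted from~\cite[Section 4]{DGR}. It involves a second partition, because the scale at which distortion is small is chosen after $\cP$.

\begin{definition}[Skeleton]
Let $\cQ$ be a regular partition refining $\cP$, and let $\delta>0$ and $n_0\ge1$. A \emph{skeleton of length $N$} is a set $\fX\subset\cQ^N$ of words such that:
\begin{itemize}
\item[(i)] the points whose $(T,\cQ,N)$-name lies in $\fX$ form a set of volume greater than $1-2\varepsilon$;
\item[(ii)] every $w\in\fX$ is the $(T,\cQ,N)$-name of a point $x_w$ with $\varphi^T_N(x_w)\ge N(\chi-\delta)$;
\item[(iii)] in the projection of each $w\in\fX$ to $\cP^N$, the frequencies of the subwords of length $n_0$ are $\delta$-close in $\ell^1$ to their $\beta$-probabilities;
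\item[(iv)] each word in $\cP^N$ is the projection of at most $e^{N(\chi-h+2\delta)}$ words of $\fX$.
\end{itemize}
\end{definition}

\subsection{Skeleton-based approximation}

The next result is the technical core of the paper. Its proof is completed in Section~\ref{s:process}. It assumes neither smoothness nor ergodicity of the perturbation.

\begin{theorem}\label{t:key}
Let $T\in\Diff^1_m(M)$ satisfy Axioms Dom, Exp($\varepsilon$), and Ber($\varepsilon$), and let $\cP$ be a regular partition.

Then every $S$ in some neighborhood of $T$ satisfies
\[
\bar d\big([S,m,\cP],[T,\mu,\cP]\big)<4\varepsilon.
\]
\end{theorem}

\subsection{Existence of skeletons}

\begin{proposition}\label{p:skeleton}
Given $\cQ$, $\delta$, and $n_0$, there are skeletons of every sufficiently large length.
\end{proposition}

\begin{proof}
Let $\cP_N(x)$ and $\cQ_N(x)$ be the sets of points with the same $(T,\cP,N)$-name and the same $(T,\cQ,N)$-name as $x$, respectively. By Axiom Ber($\varepsilon$), the entropy of $[T,\mu,\cQ]$ is at most $\chi$. We apply the theorems of Birkhoff and of Shannon--McMillan--Breiman. For large $N$ they give a set of $\mu$-measure greater than $1-\varepsilon$ whose points $x$ satisfy the estimates in (ii) and (iii), as well as
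\[
\mu(\cQ_N(x))\ge e^{-N(\chi+\delta)}\quad\text{and}\quad\mu(\cP_N(x))\le e^{-N(h-\delta)}.
\]
Let $\fX$ consist of the names of these points. The two displayed inequalities give (iv). Item (i) follows from $m(B)(1-\varepsilon)>1-2\varepsilon$.
\end{proof}

\section{Itineraries with variable transition times}\label{s:volume}

We keep the constants of Section~\ref{ss:dist}. We estimate the volume of the points which follow prescribed words during some intervals of time and are unconstrained in between. The bundle $E^+$ may be contracted during the transitions. This does no harm if each prescribed word starts in $\Lambda_S$, because Lemma~\ref{l:cover} then restores disks of a fixed size.

\begin{proposition}\label{p:volume}
There is $C\ge1$ with the following property. Let $S\in\cV$ and $N\ge N_0$, and let $\cQ$ be a partition of diameter at most $\rho/2$. Consider integers $0\le i_1<\cdots<i_k<n$, words $w_1,\ldots,w_k\in\cQ^N$, and a number $\chi'$ such that $\varphi^S_N\ge N\chi'$ at every point whose $(S,\cQ,N)$-name is one of these words.

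Then the set
\[
A\eqdef\{x\colon S^{i_jN}x\text{ lies in }\Lambda_S\text{ and has name }w_j,\text{ for }j=1,\ldots,k\}
\]
satisfies
\[
m(A)\le C^k\exp(3\delta nN-kN\chi').
\]
\end{proposition}

It is essential that $C$ does not depend on $N$.

\begin{proof}
The case $k=0$ is trivial. Otherwise, for $1\le j\le k$ let
\[
A_j\eqdef\{x\colon S^{(i_r-i_j)N}x\text{ lies in }\Lambda_S\text{ and has name }w_r,\text{ for }r=j,\ldots,k\}
\]
and
\[
p_j\eqdef\sup\vol_D\big(A_j\cap D(z,s)\big),
\]
where the supremum runs over all pointed disks. All points of $A_k$ have the same name, so Lemma~\ref{l:ball} gives
\begin{equation}\label{e:last}
p_k\le C_1e^{\delta N-N\chi'}.
\end{equation}

Let $j<k$ and $\ell=(i_{j+1}-i_j)N$, so that $S^\ell A_j\subset A_{j+1}\subset\Lambda_S$. Fix a pointed disk $(D,z)$ such that $D(z,s)$ meets $A_j$, and put $D'=S^\ell D$. Choose a maximal family of points $x_1,\ldots,x_q\in A_j\cap D(z,s)$ whose images under $S^\ell$ are at mutual intrinsic distance greater than $s$ in $D'$. It is finite by compactness. Set
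\[
V_b\eqdef S^{-\ell}\big(D'(S^\ell x_b,s)\big),\qquad
V_b'\eqdef S^{-\ell}\big(D'(S^\ell x_b,s/2)\big).
\]
The sets $V_b$ cover $A_j\cap D(z,s)$, and the sets $V_b'$ are pairwise disjoint.

By Lemma~\ref{l:cover}, each $(D',S^\ell x_b)$ is a pointed disk. By the same lemma and (D2), the logarithm of the Jacobian of $S^\ell$ along $D$ differs from $\varphi^S_\ell(x_b)$ by at most $\delta\ell$ on $V_b$. Using the definition of $p_{j+1}$ and (D4), we obtain
\[
\vol_D(A_j\cap V_b)\le e^{\delta\ell-\varphi^S_\ell(x_b)}p_{j+1}
\quad\text{and}\quad
\vol_DV_b'\ge e^{-\delta\ell-\varphi^S_\ell(x_b)}v.
\]
Hence
\begin{equation}\label{e:cancel}
\vol_D\big(A_j\cap D(z,s)\big)\le v^{-1}e^{2\delta\ell}p_{j+1}\sum_b\vol_DV_b'.
\end{equation}
Note that the Jacobian along the transition has cancelled.

All the points $x_b$ have the name $w_j$, so their first $N$ iterates are within $\rho/2$ of those of $x_1$. By Lemma~\ref{l:cover}, every $V_b'$ is therefore contained in the set $W$ of Lemma~\ref{l:ball} associated to $x_1$. So the sum in~\eqref{e:cancel} is at most $C_1e^{\delta N-N\chi'}$. As $\ell\ge N$, we conclude that
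\begin{equation}\label{e:step}
p_j\le C_1v^{-1}\exp\big(3\delta(i_{j+1}-i_j)N-N\chi'\big)\,p_{j+1}.
\end{equation}

Finally, cover $M$ by finitely many small coordinate boxes, each foliated by parallel plaques contained in balls $D(z,s)$ of pointed disks. Since $S$ preserves $m$, Fubini's theorem gives $m(A)=m(A_1)\le C_2p_1$, with $C_2$ depending only on the boxes. The proposition follows from~\eqref{e:last}, \eqref{e:step}, and $i_k-i_1+1\le n$.
\end{proof}

\section{Skeleton-based processes}\label{s:process}

We now prove Theorem~\ref{t:key}.

\subsection{Outline of the construction}

We cut the $S$-orbit of a random point into blocks of length $N$. A block is kept if it starts in $\Lambda_S$ and follows a word of the skeleton. Every other block is replaced by an independent sample of $\beta$. This changes a proportion less than $3\varepsilon$ of the symbols. We will see that the new process approximates $\beta$ in distribution and in entropy, with an error that can be made arbitrarily small while $\varepsilon$ stays fixed.

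\subsection{Choosing quantifiers}

By (O1), $\beta$ is a Bernoulli process. We make the following choices, in this order.
\begin{enumerate}
\item Take $n_0$ and $\gamma$ from Lemma~\ref{l:fd} applied to $\beta$ and $\varepsilon$, and put $\delta=\gamma/10$.
\item Take $\rho$, $\cV$, and $N_0$ from Section~\ref{ss:dist}, and $C$ from Proposition~\ref{p:volume}.
\item Take a regular partition $\cQ$ which refines $\cP$ and has diameter at most $\rho/2$.
\item By Proposition~\ref{p:skeleton}, take a skeleton $\fX$ whose length $N\ge N_0$ satisfies
\begin{equation}\label{e:N}
\log(2C)\le\delta N\quad\text{and}\quad 2n_0\le\delta N.
\end{equation}
\item Shrink $\cV$ so that item (i) of the definition of a skeleton holds with every $S\in\cV$ in place of $T$. This is possible because $\cQ$ is regular.
\end{enumerate}

Fix $S\in\cV$. If $x$ has $(S,\cQ,N)$-name $w\in\fX$, then $S^jx$ and $T^jx_w$ lie in the same atom for $j<N$. Thus (ii) and (D2) give
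\begin{equation}\label{e:jac}
\varphi^S_N(x)\ge N(\chi-2\delta).
\end{equation}
Let $G$ be the set of points of $\Lambda_S$ whose $(S,\cQ,N)$-name lies in $\fX$. Then $m(G)>1-3\varepsilon$.

\subsection{Defining the process}

Let $x$ be distributed according to $m$. For $i\in\mathbb Z$, let $X_i$ be the $(S,\cP,N)$-name of $S^{iN}x$. Let $Z_i$, $i\in\mathbb Z$, be random words, independent of each other and of $x$, whose law is the marginal $\beta_N$ of $\beta$ on $\cP^N$. Define
\[
Y_i\eqdef\begin{cases}X_i&\text{if }S^{iN}x\in G,\\ Z_i&\text{otherwise.}\end{cases}
\]
Concatenating the $X_i$ and the $Y_i$ gives two random sequences in $\cP^{\mathbb Z}$. Their joint law is invariant under the $N$th power of the shift. Its average over $N$ consecutive shifts is a joining of $[S,m,\cP]$ with a process which we call $\nu$. Therefore
\begin{equation}\label{e:close}
\bar d([S,m,\cP],\nu)\le1-m(G)<3\varepsilon.
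\end{equation}

\subsection{Controlling entropy}

Write $H$ for the Shannon entropy. Given $n\ge1$, consider the random set $I\eqdef\{0\le i<n\colon S^{iN}x\in G\}$ and let $X_I\eqdef(X_i)_{i\in I}$.

Fix a value of the pair $(I,X_I)$ and let $k=\lvert I\rvert$. By (iv), at most $e^{kN(\chi-h+2\delta)}$ sequences of words of $\fX$ project to $X_I$. By~\eqref{e:jac}, Proposition~\ref{p:volume} applies to each of them with $\chi'=\chi-2\delta$. So this value has probability at most
\[
e^{kN(\chi-h+2\delta)}\cdot C^ke^{3\delta nN-kN(\chi-2\delta)}\le C^ne^{7\delta nN-kNh}.
\]
We take logarithms and expectations, and use $H(I)\le n\log2$ and~\eqref{e:N}. This gives
\[
H(X_I\mid I)\ge Nh\,\mathbb E\lvert I\rvert-7\delta nN-n\log(2C)\ge Nh\,\mathbb E\lvert I\rvert-8\delta nN.
\]
Conditionally on $I$, the replaced blocks are independent of each other and of $X_I$. Each has entropy $H(\beta_N)\ge Nh$. Hence
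\[
H(Y_0,\ldots,Y_{n-1})\ge H(X_I\mid I)+\big(n-\mathbb E\lvert I\rvert\big)Nh\ge nN(h-8\delta).
\]
Averaging over $N$ shifts does not change the entropy per symbol, so
\begin{equation}\label{e:entropy}
h(\nu)\ge h-8\delta>h(\beta)-\gamma.
\end{equation}

\subsection{Controlling frequencies -- Proof of Theorem~\ref{t:key}}

Consider the vector of frequencies of the subwords of length $n_0$ in $Y_0$. If $x\in G$, it is $\delta$-close to the marginal $\beta_{n_0}$ by (iii). Conditionally on $x\notin G$, its expectation equals $\beta_{n_0}$.

The marginal $\nu_{n_0}$ differs from the expectation of this vector only because of subwords which meet two blocks. These contribute at most $2n_0/N\le\delta$ in $\ell^1$. Thus $\nu_{n_0}$ is within $2\delta<\gamma$ of $\beta_{n_0}$.

By~\eqref{e:entropy} and Lemma~\ref{l:fd}, we have $\bar d(\nu,\beta)<\varepsilon$. Together with~\eqref{e:close}, this proves the theorem. \qed

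\section{Proofs of the main results}\label{s:proofs}

\subsection{The axioms hold for smooth approximations}

We use the following facts about a $C^2$ volume-preserving diffeomorphism $S$, due to Pesin~\cite{Pes}; see also~\cite{BP}.
\begin{itemize}
\item[(P1)] Up to a null set, the set of points with no zero exponent is a disjoint union of at most countably many sets of positive volume, which we call \emph{pieces}. They are permuted by $S$, each is periodic, and the return map to each of them is Bernoulli.
\item[(P2)] On this set the stable and unstable laminations are absolutely continuous. That is, holonomies between transversals preserve null sets, a set of volume zero has zero leaf volume in almost every leaf, and the conditional measures of $m$ on leaves are absolutely continuous.
\end{itemize}

\begin{proposition}\label{p:smooth}
Let $f\in\Diff^1_m(M)$ be nonuniformly Anosov and weakly mixing. There is $k\ge1$ with the following property. For every $\varepsilon\in(0,1/8)$ and every $C^2$ map $g\in\Diff^1_m(M)$ sufficiently $C^1$-close to $f$, the map $g^k$ satisfies Axioms Dom, Exp($4\varepsilon$), and Ber($4\varepsilon$).
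\end{proposition}

\begin{proof}
By domination and the subadditive ergodic theorem, we can fix $k$ such that $F=f^k$ satisfies Axiom Dom and the functions $\log\conorm(DF|_{E^+})$ and $\log\conorm(DF^{-1}|_{E^-})$ have positive integrals. Choose continuous functions $\psi^+$ and $\psi^-$ which are strictly smaller than these two functions, respectively, and whose integrals exceed some $2c>0$.

The map $F$ is weakly mixing. Apply Lemma~\ref{l:block} to $(F,\psi^+)$ and to $(F^{-1},\psi^-)$. We obtain $K$ such that, for all $S$ near $F$, the set $\Delta_S$ of points $x$ satisfying
\[
\sum_{j=1}^n\psi^+(S^{-j}x)\ge cn-K\quad\text{and}\quad\sum_{j=1}^n\psi^-(S^{j}x)\ge cn-K\qquad\text{for all }n\ge1
\]
has volume greater than $1-\varepsilon$. In particular, Axioms Dom and Exp($4\varepsilon$) hold near $F$.

For $x\in\Delta_S$, the norms of $DS^{-n}$ on $E^+_S(x)$ and of $DS^n$ on $E^-_S(x)$ are at most $e^{K-cn}$, and so are the products of the corresponding one-step norms. By the stable manifold theorem for dominated splittings (see~\cite[Section 8]{ABC} and~\cite{AB}), the points of $\Delta_S$ have local unstable and stable manifolds. These are tangent to thin cones around $E^+$ and $E^-$, and their size is bounded below independently of $x$ and of $S$ near $F$. Hence there is $r>0$, independent of $S$, such that $W^u_{\rm loc}(x)$ and $W^s_{\rm loc}(y)$ intersect transversely whenever $x,y\in\Delta_S$ and $d(x,y)<r$.

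Fix a regular partition $\cQ$ of diameter less than $r$ whose atoms have positive volume. Let $S=g^k$, with $g$ of class $C^2$ and close to $f$. Almost every point of $\Delta_S$ belongs to a piece.

\smallskip\noindent\emph{Step 1: for each $Q\in\cQ$, the set $\Delta_S\cap Q$ lies in a single piece, up to a null set.}
This is Hopf's argument. Suppose that the pieces $B$ and $B'$ both meet $\Delta_S\cap Q$ in positive volume, and let $p$ be a common period. Both are ergodic components of $S^p$. Let $\widehat B$ and $\widehat B'$ be the sets of their forward generic points under $S^p$. These sets are saturated by stable manifolds.

By (P2), there is $x\in\Delta_S\cap Q$ such that the set
\[
Z\eqdef W^u_{\rm loc}(x)\cap\Delta_S\cap Q\cap\widehat B
\]
has positive leaf volume. There is also $y\in\Delta_S\cap Q$ such that almost every point of $W^u_{\rm loc}(y)$ lies in $\widehat B'$. Indeed, for almost every $y\in B'$ all points of $W^u(y)$ are backward generic for $B'$, and the points which are backward but not forward generic for $B'$ form a null set.

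The stable holonomy maps $Z$ into $W^u_{\rm loc}(y)$. Its image lies in $\widehat B$ and has positive leaf volume by (P2). Therefore $\widehat B$ meets $\widehat B'$, and $B=B'$.

We denote this piece by $\pi(Q)$, choosing any piece if $\Delta_S\cap Q$ is null.

\smallskip\noindent\emph{Step 2: one piece is large.}
Since $F$ is weakly mixing, there is $n\ge1$ such that
\[
m(Q\cap F^{-n}Q')>(1-\varepsilon)\,m(Q)\,m(Q')\quad\text{for all }Q,Q'\in\cQ.
\]
As $\cQ$ is regular and independent of $S$, we can assume that the same inequalities hold for $S$.

If $\pi(Q')\ne S^n\pi(Q)$, then $Q\cap S^{-n}Q'$ is almost disjoint from $\Delta_S\cap S^{-n}\Delta_S$. So the sum of $m(Q)m(Q')$ over all such pairs is at most $2\varepsilon/(1-\varepsilon)<3\varepsilon$. For a piece $B$, let $t(B)$ be the total volume of the atoms $Q$ with $\pi(Q)=B$. Then
\[
\sum_Bt(B)=1\quad\text{and}\quad\sum_Bt(B)\,t(S^nB)>1-3\varepsilon.
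\]
Thus some piece $B$ has $t(B)>1-3\varepsilon$. By Step 1, $m(B)>1-4\varepsilon>1/2$.

Since $S$ permutes the pieces and preserves volume, $B$ is invariant. It is Bernoulli by (P1). It meets $\Delta_S$ in positive volume, so its exponents are positive along $E^+_S$ and negative along $E^-_S$. Ruelle's inequality now gives Axiom Ber($4\varepsilon$).
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}\label{ss:baire}

Fix an increasing sequence of regular partitions $\cP_j$ whose diameters tend to zero. For $i,j,k\ge1$, let $\cO_{i,j,k}$ be the interior of the set of maps $g\in\Diff^1_m(M)$ such that $[g^k,m,\cP_j]$ is at $\bar d$-distance less than $1/i$ from some Bernoulli process. The boundary of an open set is nowhere dense. Hence, with $\cR_0$ as in the introduction, the set
\[
\cR\eqdef\cR_0\setminus\bigcup_{i,j,k}\partial\cO_{i,j,k}
\]
is residual.

Let $f\in\cR$, and assume that its exponents do not all vanish almost everywhere. Then $f$ is nonuniformly Anosov and weakly mixing. Let $k$ be given by Proposition~\ref{p:smooth}. Fix $i$ and $j$, and take $\varepsilon<1/(16i)$.

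By Avila's regularization theorem~\cite{Avi}, $f$ is a $C^1$-limit of smooth volume-preserving diffeomorphisms $g$. When $g$ is close enough to $f$, Proposition~\ref{p:smooth} and Theorem~\ref{t:key} show that $g\in\cO_{i,j,k}$. Thus $f$ lies in the closure of $\cO_{i,j,k}$. It does not lie in the boundary, so $f\in\cO_{i,j,k}$.

This holds for all $i$ and $j$, with the same $k$. By (O2), every $[f^k,m,\cP_j]$ is a Bernoulli process. By (O3), $(f^k,m)$ is Bernoulli, and by (O4) so is $(f,m)$. \qed

\subsection{Proof of Theorem~\ref{t:stable}}

Choose $k$ such that $T=f^k$ satisfies Axiom Dom and $\int\log\conorm(DT|_{E^+})\,dm>0$. The map $T$ is Bernoulli. By Lemma~\ref{l:block} and Ruelle's inequality, it satisfies Axioms Exp($\eta$) and Ber($\eta$) for every $\eta\in(0,1)$, with $B=M$.

Take $\eta<\varepsilon/4$ so small that $d(x,y)\le\eta$ implies $d(f^ix,g^iy)\le\varepsilon$ for $0\le i<k$ and all $g$ near $f$. Let $\cP$ be a regular partition of diameter at most $\eta$. For $g$ near $f$, Theorem~\ref{t:key} gives a joining of $[f^k,m,\cP]$ and $[g^k,m,\cP]$ under which the symbols at time zero differ with probability less than $4\eta$.

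Its relatively independent extension is an $(f^k\times g^k)$-invariant probability $\lambda_0$ on $M\times M$ with marginals $m$, and $\lambda_0\{d(x,y)>\eta\}<4\eta$. The measure
\[
\lambda\eqdef\frac1k\sum_{i=0}^{k-1}(f^i\times g^i)_\ast\lambda_0
\]
has the required properties. \qed

\subsection{Proof of Theorem~\ref{t:attr}}

Here neighborhoods are taken in $\Di\!f\!f^1(M)$, the space of all $C^1$ diffeomorphisms. By structural stability, for $f$ in a neighborhood $\cU$ of $f_0$ there is a conjugacy from $\Gamma$ to its continuation, depending continuously on $f$. It transports the potential to a continuous function $\Phi_f$ on $\Gamma$, which depends continuously on $f$ in the uniform norm. So we may work with the equilibrium states of $(f_0|_\Gamma,\Phi_f)$. They exist, because expansiveness makes entropy upper semicontinuous.

Fix a countable dense set of $C^2$ maps in $\cU$. For each such $g$, the equilibrium state $\mu_g$ is unique and Bernoulli~\cite{Bow}. Choose a partition $\cP$ of $\Gamma$ whose diameter is less than an expansivity constant and whose boundary is null for all the $\mu_g$. The coding by $\cP$ is injective.

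Let $f_i\to g$ and let $\nu_i$ be equilibrium states for $\Phi_{f_i}$. Pressure is continuous in the potential and entropy is upper semicontinuous. Hence $\nu_i\to\mu_g$ and $h(f_0,\nu_i)\to h(f_0,\mu_g)$. By Lemma~\ref{l:fd}, the associated processes converge in $\bar d$.

Therefore, for each $i\ge1$ there is an open and dense set of $f\in\cU$ for which the processes of all equilibrium states are within $1/i$ of a single Bernoulli process. For $f$ in the intersection of these sets, the equilibrium state is unique, and it is Bernoulli by (O2). \qed

\section{Examples}\label{s:examples}

\subsection{Anosov diffeomorphisms}

Near an Anosov diffeomorphism, a fixed iterate of every map satisfies Axioms Dom and Exp($\varepsilon$) with $\Lambda_S=M$. If the map is $C^2$ and preserves $m$, then it is Bernoulli, so Axiom Ber($\varepsilon$) holds with $B=M$. In this case the argument of Section~\ref{ss:baire} needs neither~\cite{ACW} nor Proposition~\ref{p:smooth}, but only the density of smooth maps. By Zehnder's approximation theorem~\cite{Zeh}, it also shows that $C^1$-generic symplectic Anosov diffeomorphisms are Bernoulli.

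\subsection{Examples with zero exponents}

Every ergodic automorphism of a torus is Bernoulli~\cite{Kat}. Let $E^+$ be the invariant subspace of the eigenvalues of modulus greater than one, and let $E^-$ be its invariant complement. Then Theorem~\ref{t:stable} applies, whatever the dimension of the central space. Thus every $C^1$-small volume-preserving perturbation has a joining with the automorphism that is concentrated near the diagonal, even if the perturbation is not ergodic.

\section*{Appendix. Bernoulli processes}

A \emph{process} is a shift-invariant probability on the two-sided sequences over a finite alphabet. It is a \emph{Bernoulli process} if it is isomorphic to a possibly trivial Bernoulli shift. For two processes on the same alphabet, $\bar d(\nu,\nu')$ is the minimum, over their shift-invariant joinings, of the probability that the symbols at time zero differ. This is a metric, and it is convex and weak$\ast$ lower semicontinuous. The following results are due to Ornstein~\cite{Orn}; see also~\cite{Shi}.
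\begin{itemize}
\item[(O1)] Every finite partition of a Bernoulli shift defines a Bernoulli process. Every Bernoulli process $\beta$ is finitely determined: if ergodic processes $\nu_i$ converge to $\beta$ in the weak$\ast$ topology and in entropy, then $\bar d(\nu_i,\beta)\to0$.
\item[(O2)] A $\bar d$-limit of Bernoulli processes is a Bernoulli process.
\item[(O3)] If an increasing sequence of finite partitions generates the $\sigma$-algebra of an automorphism and each of them defines a Bernoulli process, then the automorphism is Bernoulli.
\item[(O4)] If a positive power of an automorphism is Bernoulli, then so is the automorphism.
\end{itemize}

\begin{thebibliography}{99}

\bibitem{ABC} F. Abdenur, C. Bonatti, and S. Crovisier, \emph{Nonuniform hyperbolicity for $C^1$-generic diffeomorphisms}, Israel J. Math. \textbf{183} (2011), 1--60.

\bibitem{ABV} J. F. Alves, C. Bonatti, and M. Viana, \emph{SRB measures for partially hyperbolic systems whose central direction is mostly expanding}, Invent. Math. \textbf{140} (2000), 351--398.

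\bibitem{Avi} A. Avila, \emph{On the regularization of conservative maps}, Acta Math. \textbf{205} (2010), 5--18.

\bibitem{AB} A. Avila and J. Bochi, \emph{Nonuniform hyperbolicity, global dominated splittings and generic properties of volume-preserving diffeomorphisms}, Trans. Amer. Math. Soc. \textbf{364} (2012), 2883--2907.

\bibitem{ACW} A. Avila, S. Crovisier, and A. Wilkinson, \emph{Diffeomorphisms with positive metric entropy}, Publ. Math. IH\'ES \textbf{124} (2016), 319--347; arXiv:1408.4252.

\bibitem{BP} L. Barreira and Ya. Pesin, \emph{Nonuniform hyperbolicity}, Cambridge University Press, 2007.

\bibitem{Boc} J. Bochi, \emph{Genericity of zero Lyapunov exponents}, Ergodic Theory Dynam. Systems \textbf{22} (2002), 1667--1696.

\bibitem{Bow} R. Bowen, \emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Lecture Notes in Math. 470, Springer, 1975.

\bibitem{DGR} L. J. D\'iaz, K. Gelfert, and M. Rams, \emph{Nonhyperbolic step skew-products: Ergodic approximation}, arXiv:1602.06845.

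\bibitem{GTW} E. Glasner, J.-P. Thouvenot, and B. Weiss, \emph{On some generic classes of ergodic measure preserving transformations}, Trans. Moscow Math. Soc. \textbf{82} (2021).

\bibitem{Kat} Y. Katznelson, \emph{Ergodic automorphisms of $T^n$ are Bernoulli shifts}, Israel J. Math. \textbf{10} (1971), 186--195.

\bibitem{LS} S. Luzzatto and F. J. S\'anchez-Salas, \emph{Uniform hyperbolic approximations of measures with non-zero Lyapunov exponents}, Proc. Amer. Math. Soc. \textbf{141} (2013), 3157--3169.

\bibitem{Orn} D. S. Ornstein, \emph{Ergodic theory, randomness, and dynamical systems}, Yale University Press, 1974.

\bibitem{OW} D. S. Ornstein and B. Weiss, \emph{Statistical properties of chaotic systems}, Bull. Amer. Math. Soc. \textbf{24} (1991), 11--116.

\bibitem{Pes} Ya. B. Pesin, \emph{Characteristic Lyapunov exponents and smooth ergodic theory}, Russian Math. Surveys \textbf{32} (1977), no.~4, 55--114.

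\bibitem{Qiu} H. Qiu, \emph{Existence and uniqueness of SRB measure on $C^1$ generic hyperbolic attractors}, Comm. Math. Phys. \textbf{302} (2011), 345--357.

\bibitem{Qua} A. Quas, \emph{Non-ergodicity for $C^1$ expanding maps and $g$-measures}, Ergodic Theory Dynam. Systems \textbf{16} (1996), 531--543.

\bibitem{RY} C. Robinson and L.-S. Young, \emph{Nonabsolutely continuous foliations for an Anosov diffeomorphism}, Invent. Math. \textbf{61} (1980), 159--176.

\bibitem{Shi} P. C. Shields, \emph{The ergodic theory of discrete sample paths}, Graduate Studies in Math. 13, Amer. Math. Soc., 1996.

\bibitem{ST} W. Sun and X. Tian, \emph{Dominated splitting and Pesin's entropy formula}, Discrete Contin. Dyn. Syst. \textbf{32} (2012), 1421--1434.

\bibitem{Zeh} E. Zehnder, \emph{Note on smoothing symplectic and volume-preserving diffeomorphisms}, Lecture Notes in Math. 597, Springer, 1977, 828--854.

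\end{thebibliography}

\end{document}
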